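\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\ve{\varepsilon}
\def\1{\mathbf 1}

\title{The harmonic measure of balls in critical planar percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider critical site percolation on the triangular lattice, conditioned to connect the origin to the boundary of the ball of radius $n$, and run simple random walk on the open cluster until it hits this boundary. The walk can exit through $n^{2/3+o(1)}$ sites. We prove that there is a constant $\beta\in(0,2/3)$ such that the exit distribution gives mass $n^{-\beta+o(1)}$ to its typical point, and is therefore essentially carried by only $n^{\beta+o(1)}$ sites. The error probabilities decay polynomially, and the same exponent governs all intermediate scales. It follows that the exit distribution of the $\mathrm{CLE}_6$ Brownian motion from a typical box almost surely has exact dimension $\beta$.

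\smallskip
\noindent{\bf AMS 2020 Classification Numbers.} 60K35, 60K37, 60J45, 82B43.
\end{abstract}

\section{Introduction}

Harmonic measure is often carried by a set much smaller than the boundary on which it lives. For Brownian motion, this dimension drop appears in the theorems of Makarov~\cite{Mak} and Bourgain~\cite{Bou}. Lyons, Pemantle and Peres~\cite{LPP} established it for random walk on supercritical Galton--Watson trees. Curien and Le Gall~\cite{CLG} then treated critical trees with finite variance: generation $n$ has about $n$ vertices, but the walk typically reaches it inside a set of $n^{b+o(1)}$ vertices, where $b\approx0.78$. Lin~\cite{Lin} extended this to offspring laws in stable domains of attraction. The proofs on trees rest on the branching property and on the recursion satisfied by conductances.

In this paper we prove the corresponding result for critical percolation in the plane, where the clusters contain cycles at all scales and neither tool is available. The rigorous study of random walk on these clusters goes back to Kesten~\cite{KesIIC,KesRW}. Its scaling limit was recently obtained by \DJ ankovi\'c, Markering, Miller and Yuan~\cite{DMMY}, together with exponents for distances, resistances and return probabilities. A scaling limit describes the exit distribution only at macroscopic resolution. To our knowledge, neither the existence of an exponent for this distribution nor any dimension drop was known. See~\cite{BS} for related questions about hitting measures on planar fractal graphs. The measure considered here differs from the one in~\cite{Dup}, where a Brownian motion approaches the cluster from outside.

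We identify the triangular lattice with $\Z^2$, with edges in the directions $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,-1)$. Distances refer to the maximum norm, and $B(x,r)=\{y:\|y-x\|<r\}$. Set $\Lambda_n=\{x:\|x\|\le n\}$ and $\partial\Lambda_n=\{x:\|x\|=n\}$. Under $\P$, the sites are independently open or closed with probability $1/2$. We write $\P_n$ for $\P$ conditioned on the existence of an open path from $0$ to $\partial\Lambda_n$. Simple random walk jumps from an open site to a uniformly chosen open neighbour. Given the configuration, the \emph{harmonic measure} $\mu_n$ is the law of the first site of $\partial\Lambda_n$ visited by the walk started at $0$. Its support is denoted by $V_n$.

\begin{theorem}\label{thm:discrete}
There is a constant $\beta\in(0,\frac23)$ with the following property. For every $\delta>0$ there are $c,C>0$ such that, for all $n\ge1$,
\begin{equation}\label{eq:main}
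\E_n\Big[\mu_n\big(\{x:\mu_n(x)\notin[n^{-\beta-\delta},n^{-\beta+\delta}]\}\big)\Big]\le Cn^{-c}.
\end{equation}
On the other hand, $\log\#V_n/\log n\to\frac23$ in $\P_n$-probability. Both statements also hold for the incipient infinite cluster.
\end{theorem}

Thus, with high probability, some set of at most $n^{\beta+\delta}$ sites carries all but a polynomially small part of $\mu_n$, whereas every set of at most $n^{\beta-2\delta}$ sites has polynomially small mass. In electrical terms, a current injected at the origin enters the grounded boundary through a polynomially small fraction of the available contacts.

The same exponent appears in the continuum. Fix $m\ge1$, and consider the $m$-th largest gasket of a nested $\mathrm{CLE}_6$ in $(0,1)^2$, in the coordinates used above. Let $Y$ be the Brownian motion on this gasket constructed in~\cite{AMY,MY}, viewed as a path in the plane and started from a point sampled from the gasket measure. For a box $\Lambda=u+[-a,a]^2\subset(0,1)^2$, let $G$ be the event that $Y_0$ is in the interior of $\Lambda$ and the gasket is not contained in $\Lambda$. On $G$, let $\mu_\Lambda$ be the hitting distribution of $\partial\Lambda$ by $Y$, given the gasket and the starting point.

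\begin{theorem}\label{thm:continuous}
Fix $m\ge1$ and $u\in(0,1)^2$. For all but countably many $a$ such that $\Lambda\subset(0,1)^2$, almost surely on $G$, for $\mu_\Lambda$-almost every $x$,
\[
\lim_{r\downarrow0}\frac{\log\mu_\Lambda(B(x,r))}{\log r}=\beta,
\]
where $\beta$ is the constant of Theorem~\ref{thm:discrete}. In particular, $\mu_\Lambda$ has Hausdorff dimension $\beta$.
\end{theorem}

Both (\ref{eq:main}) and Theorem~\ref{thm:continuous} follow from an estimate which is uniform in the resolution and in the starting point. Let $\mu^z_n$ be the hitting distribution of $\partial\Lambda_n$ from $z$. For $1\le r\le n$, set
\[
\mathrm{err}_\delta(\mu;r,n)=\mu\big(\{x:\mu(B(x,r))\notin[(r/n)^{\beta+\delta},(r/n)^{\beta-\delta}]\}\big).
\]

\begin{proposition}\label{prop:global}
Let $\delta>0$ and $\eta\in(0,1)$. There are $c,C>0$ and random variables $Z_{n,r}$, $1\le r\le n$, determined by the sites $x$ with $(1-\eta)n<\|x\|\le n$, such that $\E[Z_{n,r}]\le C(r/n)^c$ and
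\[
\mathrm{err}_\delta(\mu^z_n;r,n)\le Z_{n,r}
\]
for every $z$ with $\|z\|\le(1-\eta)n$ which is joined to $\partial\Lambda_n$ by an open path.
\end{proposition}

The paper is organized as follows. In Section~\ref{sec:half} we work near a flat piece of boundary, with an arbitrary environment further away. We show that, at any scale, the configuration around the exit point has a bounded density with respect to ordinary percolation (Proposition~\ref{prop:dom}). This replaces the bound on the law of the subtree selected by harmonic measure in~\cite{CLG,Lin}. We also show that any local pattern of positive probability captures a positive share of the harmonic measure (Proposition~\ref{prop:pattern}).

In Section~\ref{sec:beta} we construct $\beta$. We have no stationary environment to which an ergodic theorem could be applied. Instead, a martingale argument shows that neighbouring boxes have almost the same entropy, and patterns containing a cut vertex force this entropy to be almost deterministic. We then add up entropies over blocks of scales, as in~\cite{CLG,Lin} and in the method of local entropy averages~\cite{HS}. The inequality $\beta<2/3$ comes from comparing harmonic measure with a uniform measure through Shannon's inequality, an idea of~\cite{LPP}. Section~\ref{sec:proofs} contains the proofs of the results stated above, and Section~\ref{sec:comments} some questions. Four auxiliary lemmas are proved in Section~\ref{sec:appendix}.

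Apart from classical facts on percolation and electrical networks, our only input is the scaling limit theorem of the preprint~\cite{DMMY}. It is stated as Theorem~\ref{thm:input} and used through Lemmas~\ref{lem:tube} and~\ref{lem:exit}.

\section{The half-plane setting}\label{sec:half}

All logarithms are in base $2$. The letters $c,C$ denote positive constants which may change from line to line. We omit integer parts when they play no role.

\subsection{Arm estimates}

Let $\HH=\Z\times\Z_+$ and $L=\Z\times\{0\}$. We identify $L$ with $\Z$, and call the second coordinate of a site its height. For $x\in L$, set
\[
D(x,r)=\{y\in\HH:\|y-x\|\le r\},\qquad A(x;r,R)=\{y\in\HH:r\le\|y-x\|\le R\}.
\]
A \emph{crossing} of $A(x;r,R)$ is a path in it from distance $r$ to distance $R$. An \emph{arch} is a path in it joining the two components of $L\cap A(x;r,R)$. Crossings of rectangles are taken to be self-avoiding, and to meet the two relevant sides only at their endpoints.

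Let $\pi(r,R)$ be the probability that $A(x;r,R)$ has an open crossing. We use the RSW estimates and the FKG inequality freely, as well as the following facts, for which see~\cite{Nol,SW}.
\begin{enumerate}
\item[(A1)] For $1\le r\le r'\le R$, we have $\pi(r,R)\asymp\pi(r,r')\pi(r',R)$ and $c(r/R)^{1/2}\le\pi(r,R)\le C(r/R)^c$. Moreover $\pi(1,R)=R^{-1/3+o(1)}$.
\item[(A2)] The probability that some open crossing of $A(x;r,R)$ is not joined to $L$ by an open path inside $A(x;r,R)$ is at most $C(r/R)^2$. Indeed such a crossing is flanked by two closed crossings, and this is the half-plane three-arm estimate.
\item[(A3)] The maximal number of disjoint open crossings of a rectangle, annulus or half-annulus of given shape has a geometric tail, uniformly in the scale. This follows from RSW and the BK inequality.
\end{enumerate}
We will need a second moment bound twice. It is proved in Section~\ref{sec:appendix}.

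\begin{lemma}\label{lem:second}
Let $s$ and $r\ge64s$ be powers of two, and let $x_1,\dots,x_{r/s}$ be points of $L$ with consecutive spacing $s$. Suppose that the event $E_i$ implies an open crossing of $A(x_i;4s,r/2)$, and that $\P(E_i)\ge p\,\pi(s,r)$ for each $i$. Then, with probability at least $cp^2$, at least $\frac p2\,\frac rs\,\pi(s,r)$ of the events $E_i$ occur.
\end{lemma}

\subsection{Two consequences of the scaling limit}

Restrict the percolation to $\{0,\dots,N-1\}^2$, and let $\mathcal X_N$ be the $m$-th largest monochromatic cluster, by Euclidean diameter. Let $\mathsf R_N$ be its effective resistance metric, and set $\iota_N(x)=x/N$.

\begin{theorem}[{\cite[Theorems 1.1 and 1.5]{DMMY}}]\label{thm:input}
Fix $m\ge1$.
\begin{enumerate}
\item[\rm(a)] There are constants $q_N$ such that $(\mathcal X_N,q_N^{-1}\mathsf R_N,\iota_N)$ converges in distribution, in the Gromov--Hausdorff-function topology, to a compact metric space with a continuous map into the plane, namely the $m$-th $\mathrm{CLE}_6$ gasket.
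\item[\rm(b)] Start the walk on $\mathcal X_N$ from a uniformly chosen site. There is a coupling of the rooted clusters such that, almost surely, the law of the image under $\iota_N$ of a continuous-time version of the walk converges weakly to the law of $Y$, for uniform convergence on compact time intervals.
\end{enumerate}
\end{theorem}

Convergence in the topology of (a) means that the spaces can be embedded isometrically in a common space so that the graphs of the maps converge in the Hausdorff sense. In~\cite{DMMY} the normalized counting measures converge as well, which is why uniform starting points are allowed in (b).

Let $U\subset\HH$ be finite and $\rho\ge1$. We define $T(U,\rho,c)$ as the following event: for every connected set $\Gamma\subset U$ of open sites which meets $L$ and has diameter at least $\rho$, and for every $z\in\Gamma$, the walk from $z$ has probability at least $c$ of hitting $L$ while staying within distance $\rho$ of $\Gamma$. This event is determined by the sites of $\HH$ within distance $\rho+1$ of $U$, and it implies $T(U',\rho,c)$ for $U'\subset U$.

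\begin{lemma}\label{lem:tube}
For all $\delta,\ve\in(0,1)$ there is $c>0$ such that $\P\big(T(D(x,r),\delta r,c)\big)\ge1-\ve$ for all $x\in L$ and all integers $r\ge1/\delta$.
\end{lemma}

\begin{lemma}\label{lem:exit}
Fix $m$ and $u$. For all but countably many $a$ with $\Lambda=u+[-a,a]^2\subset(0,1)^2$, the following holds in the coupling of Theorem~\ref{thm:input}(b). Put $N=\lfloor n/a\rfloor$, and let $\tilde\mu_n$ be the hitting distribution of $\lfloor Nu\rfloor+\partial\Lambda_n$ by the walk on $\mathcal X_N$. Almost surely on $G$, the image of $\tilde\mu_n$ under $\iota_N$ converges weakly to $\mu_\Lambda$.
\end{lemma}

Both lemmas are proved in Section~\ref{sec:appendix}.

\subsection{The interval selected by harmonic measure}

An \emph{interval} is a set $I=\{a,\dots,a+|I|-1\}\subset L$ whose length $|I|$ is a power of two. Its \emph{subintervals} are obtained by repeated halving, and $\D_r(I)$ is the set of those of length $r$. We put
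\[
x_I=a+\lfloor|I|/2\rfloor,\qquad D_I=D(x_I,2|I|),\qquad D_I^\circ=D(x_I,2|I|-1).
\]
If $J$ is a proper subinterval of $I$, then $D_J\subset D_I^\circ$.

An \emph{exterior} $\xi$ for $I$ consists of a configuration on $\HH\setminus D_I^\circ$, a set of absorbing sites in $\HH\setminus D_I^\circ$, and an initial distribution on the open sites of $\HH\setminus D_I^\circ$. We complete this configuration by the percolation configuration $\omega$ in $D_I^\circ$, and we stop the walk when it hits $L$ or an absorbing site. For $x\in L$, let $\mu_\xi(x)$ be the probability that it stops at $x$. For a subinterval $J$ of $I$, set
\[
h_I(J)=\sup_\xi P_\xi(\text{the walk visits }D_J).
\]
Note that $h_I(I)=1$, and that $h_I(J)$ is determined by the restriction of $\omega$ to $D_I^\circ\setminus D_J^\circ$.

Apply the Markov property at the first visit to $D_J$. For every exterior $\xi$ for $I$, we obtain an exterior $\xi'$ for $J$ and a number $w\le h_I(J)$ such that
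\begin{equation}\label{eq:flow}
\mu_\xi=w\,\mu_{\xi'}\quad\text{on }J.
\end{equation}
Similarly, for nested subintervals $J'\subset J\subset I$,
\begin{equation}\label{eq:submult}
h_I(J')\le h_I(J)\,h_J(J'),
\end{equation}
and the two factors on the right are independent.

Let $\kappa_I$ be the maximal number of disjoint open crossings of $A(x_I;|I|,3|I|/2)$.

\begin{lemma}\label{lem:compare}
For every $\ve>0$, there exist a power of two $K\ge16$, a constant $c>0$, and events $\G_J$ determined by $D(x_J,K|J|/2)$ with $K\,\P(\G_J^c)\le\ve$, such that the following holds. For every interval $I$ with $|I|\ge K$ and every $\omega$, there are exteriors $\xi_1,\dots,\xi_{\kappa_I}$ such that
\begin{equation}\label{eq:compare}
h_I(J)\,\1_{\G_J}\le c^{-1}\sum_{i=1}^{\kappa_I}\mu_{\xi_i}\big(L\cap D(x_J,Kr/2)\big)
\end{equation}
whenever $Kr\le|I|$ and $J\in\D_r(I)$. In particular,
\begin{equation}\label{eq:compare2}
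\sum_{J\in\D_r(I)}h_I(J)\,\1_{\G_J}\le2K\kappa_I/c.
\end{equation}
\end{lemma}

\begin{proof}
Write $R=|I|$. By Menger's theorem, some set $S$ of $\kappa_I$ sites of $A(x_I;R,3R/2)$ meets all its open crossings. A trajectory which stops in $L\cap D(x_I,R)$ visits $S$, and it stays in $D(x_I,3R/2)$ after its last visit to $S$. Decomposing at this last visit gives
\[
\mu_\xi(x)=\sum_{v\in S}G_\xi(v)\,g_v(x),\qquad x\in L\cap D(x_I,R).
\]
Here $G_\xi(v)$ is the expected number of visits to $v$, and $g_v(x)$ is the probability that the walk from $v$ stops at $x$ without returning to $S$, which does not depend on $\xi$. If $g_v\not\equiv0$, then $\sup_\xi G_\xi(v)<\infty$, and we choose an exterior achieving at least half of this supremum. We obtain exteriors $\xi_1,\dots,\xi_{\kappa_I}$ such that
\begin{equation}\label{eq:finite}
\mu_\xi\le2\sum_i\mu_{\xi_i}\quad\text{on }L\cap D(x_I,R),\text{ for every }\xi.
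\end{equation}

For $|J|=r$, let $\G_J$ be the event that every open crossing of $A(x_J;2r,Kr/4)$ is joined to $L$ inside this half-annulus, and that $T(D(x_J,Kr/4),Kr/8,2c)$ holds. By (A2) and Lemma~\ref{lem:tube}, we can choose $K$, and then $c$, so that $K\,\P(\G_J^c)\le\ve$. When the walk first visits $D_J$, it is at the end of an open crossing of $A(x_J;2r,Kr/4)$. On $\G_J$, it then stops in $L\cap D(x_J,Kr/2)$ with probability at least $2c$. This set is contained in $D(x_I,R)$, so (\ref{eq:compare}) follows from (\ref{eq:finite}). Each site belongs to at most $2K$ of these sets, which gives (\ref{eq:compare2}).
\end{proof}

\begin{proposition}\label{prop:dom}
There is a constant $C_0\ge1$ such that $\sum_{J\in\D_r(I)}\E[h_I(J)]\le C_0$ for all intervals $I$ and all $r\le|I|$.
\end{proposition}

\begin{proof}
Call the sum $a(r)$, and apply Lemma~\ref{lem:compare} with $\ve=1/2$. If $Kr>|I|$, then $a(r)\le K$. Otherwise, let $\hat J\in\D_{Kr}(I)$ be the interval containing $J$. We have $h_I(J)\le h_I(\hat J)$. The event $\G_J$ is determined by $D^\circ_{\hat J}$, so it is independent of $h_I(\hat J)$. Together with (\ref{eq:compare2}), this gives
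\[
a(r)\le2K\,\E[\kappa_I]/c+\tfrac12\,a(Kr).
\]
We conclude by (A3) and iteration.
\end{proof}

We will use this proposition in the following form. Let $f_J(\omega,\nu)\ge0$ be a function of the configuration in $D_J^\circ$ and of a probability measure $\nu$ on $J$. By (\ref{eq:flow}) and independence,
\begin{equation}\label{eq:dom}
\E\Big[\sup_\xi\sum_{J\in\D_r(I)}\mu_\xi(J)f_J\big(\omega,\mu_\xi(\cdot|J)\big)\Big]\le C_0\max_{J\in\D_r(I)}\E\Big[\sup_{\xi'}\mu_{\xi'}(J)f_J\big(\omega,\mu_{\xi'}(\cdot|J)\big)\Big],
\end{equation}
where $\xi'$ ranges over the exteriors for $J$. Terms of zero mass are always omitted.

\subsection{Patterns}

Let $s$ be a power of two, at least equal to a large constant $s_0$. A \emph{stem} is an open top--bottom crossing of $[-s/16,s/16]\times[0,8s]$. A \emph{pattern at scale $s$} is the intersection of the event that a stem exists with an event determined by $D(0,3s)$. We say that it occurs at an interval $J$ of length $s$ if its translate by $x_J$ occurs.

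\begin{proposition}\label{prop:pattern}
For all $p,\ve>0$, there exist a power of two $M\ge8$ and $c>0$ such that the following holds. Let $\mathcal P$ be a pattern at scale $s$ with $\P(\mathcal P)\ge p$, and let $|I|=Ms$. Then, with probability at least $1-\ve$,
\begin{equation}\label{eq:pattern}
\sum_{J\in\D_s(I)}\mu_\xi(J)\,\1_{\{\mathcal P\text{ occurs at }J\}}\ge c\,\mu_\xi(I)\qquad\text{for every exterior }\xi.
\end{equation}
\end{proposition}

Notice that the event (\ref{eq:pattern}) is determined by $D_I^\circ$.

\begin{proof}
Take $I=[0,R)$ with $R=Ms$. We will choose successively $\delta$, $\delta'<\delta$ and $M\ge16/\delta'$, and we put $\rho=\delta'R$.

\smallskip
\textsc{First step: reduction to a bounded number of paths.} By (A1), choose $\delta$ so that, with probability at least $1-\ve/4$, neither $A(0;\delta R,R/2)$ nor $A(R;\delta R,R/2)$ has an open crossing. By RSW, choose $\delta'$ so that, with probability at least $1-\ve/4$, both $[\rho,\delta R]\times[0,\rho]$ and $[R-\delta R,R-\rho]\times[0,\rho]$ have a closed top--bottom crossing. On these events, a trajectory which stops in $I$ does so between the two closed crossings, and it stays between them after its last visit to height $\rho$. It therefore contains an open top--bottom crossing of
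\[
U=[\rho,R-\rho]\times[8s,\rho].
\]
Let $\gamma_1$ be the leftmost such crossing of $U$, let $\gamma_2$ be the leftmost one strictly to the right of $\gamma_1$, and so on up to $\gamma_{\mathsf N}$. Every open top--bottom crossing of $U$ meets some $\gamma_j$, and $\E[\mathsf N]\le C(\delta')$ by (A3).

\smallskip
\textsc{Second step: attaching a pattern.} Say that $\gamma_j$ is \emph{attached} if $\mathcal P$ occurs at some $J\in\D_s(I)$, and there is a connected set $\Gamma_j\subset D(x_I,R)$ of open sites which contains $\gamma_j$ and a stem at $J$, and whose sites of height less than $4s$ all belong to this stem.

Condition on $\{\mathsf N\ge j\}$ and on $\gamma_1,\dots,\gamma_j$. This involves only the set $W$ of sites of $U$ lying on or to the left of $\gamma_j$. Resample the sites of $W$. Conditionally, the resulting configuration $\tilde\omega$ is a critical percolation. Let $(x,8s)$ be the lower endpoint of $\gamma_j$. For each $r$ of the form $64\cdot8^is$ with $r\le\rho/8$, let $A_r$ be the translate of $A(x;r,4r)$ by $(0,4s)$.

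There are $r/s$ intervals $J\in\D_s(I)$ with $x_J\in[x+2r,x+3r)$. For each of them, let $E_J$ be the event that the following two properties hold in $\tilde\omega$:
\begin{enumerate}
\item[(i)] $\mathcal P$ occurs at $J$;
\item[(ii)] an open left--right crossing of $[x_J-s,x_J+s]\times[4s,8s]$ is joined, by an open path inside $A_r$, to an open arch of $A_r$.
\end{enumerate}
Event (ii) is increasing, depends only on sites of height at least $4s$, and has probability at least $c\,\pi(s,r)$ by RSW and FKG. Event (i) is increasing in the sites of height at least $4s$. Applying FKG conditionally on the lower sites, we see that $E_J$ has probability at least $cp\,\pi(s,r)$. By Lemma~\ref{lem:second}, applied in the half-plane above height $4s$, some $E_J$ occurs with probability at least $cp^2$. Different values of $r$ involve disjoint sets of sites. So the conditional probability that no $E_J$ occurs for any $r$ tends to $0$ as $M\to\infty$, uniformly in $s$, in $\mathcal P$ and in the conditioning.

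Suppose that $E_J$ occurs. Extend $\gamma_j$ by the vertical segment from $(x,8s)$ to $(x,4s)$, which does not meet $A_r$. The extended path cuts the strip of heights $[4s,\rho]$ in two, and the right part is disjoint from $W$. The left--right crossing in (ii) lies in the right part, and the arch meets $\gamma_j$. Hence this crossing is joined to $\gamma_j$ by an $\tilde\omega$-open path in $A_r$ which stays in the right part until it meets $\gamma_j$. The crossing and this path are thus open in $\omega$. The sites involved in (i) are also outside $W$, so $\mathcal P$ occurs at $J$ in $\omega$. Finally, the stem meets the left--right crossing. This shows that $\gamma_j$ is attached.

Since $\E[\mathsf N]\le C(\delta')$, we can now fix $M$ so that all the $\gamma_j$ are attached with probability at least $1-\ve/4$.

\smallskip
\textsc{Third step: following the connections.} By Lemma~\ref{lem:tube}, choose $c$ so that $T(D(x_I,R),s/32,c)$ has probability at least $1-\ve/4$. Work on the intersection of the four events above. The walk visits $\bigcup_j\gamma_j$ with probability at least $\mu_\xi(I)$. From any site of $\gamma_j$, it has probability at least $c$ of stopping within distance $s/32$ of $\Gamma_j$, and hence inside the corresponding interval $J$. The Markov property gives (\ref{eq:pattern}).
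\end{proof}

Our basic pattern is the \emph{bottleneck} $\mathcal B$: a stem exists, and $A(0;s,2s)$ contains an arch with at most one open site. The next lemma is proved in Section~\ref{sec:appendix}.

\begin{lemma}\label{lem:bottle}
There is $p_0>0$ such that $\P(\mathcal B)\ge p_0$ for all $s\ge s_0$.
\end{lemma}

Suppose that $\mathcal B$ occurs at a subinterval $J$ of $I$, with $|I|\ge8s$, and choose such an arch by a deterministic rule. It has exactly one open site $v$. This site lies on every stem at $J$, and on every open path in $\HH$ from the complement of $D(x_J,2s)$ to $J$. Decomposing at the last visit to $v$, we get
\begin{equation}\label{eq:local}
\mu_\xi(\cdot|J)=\nu_J\qquad\text{whenever }\mu_\xi(J)>0,
\end{equation}
where $\nu_J$ is the law of the stopping point of the walk from $v$, conditioned to stop in $J$ without returning to $v$. The measure $\nu_J$ is determined by $D(x_J,3s)$.

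\section{The exponent of harmonic measure}\label{sec:beta}

Given an interval $I$, we will often choose the exterior as a function $\xi(\omega)$ of the configuration in $D_I^\circ$. We then write $\mu=\mu_{\xi(\omega)}$ and
\[
\Q(\mathrm d\omega,\mathrm dx)=\P(\mathrm d\omega)\,\mu(\mathrm dx)\,\1_{\{x\in I\}}.
\]
This measure has total mass at most $1$. Since $D_I^\circ$ is finite, a bound on a $\Q$-integral which holds for all choices of $\xi(\cdot)$ is a bound on the corresponding expected supremum over $\xi$.

\subsection{Concentration of the entropy}

If $\nu$ is a probability measure on an interval of length at least $2^k$, let $e_k(\nu)\in[0,1]$ be its entropy on the partition into $2^k$ subintervals, divided by $k$.

\begin{proposition}\label{prop:conc}
For every $\ve>0$, there exist an integer $k$ and deterministic numbers $b(R)\in[0,1]$ such that, for every interval $I$ of length $R\ge2^k$,
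\[
\E\Big[\sup_\xi\mu_\xi(I)\,\big|e_k(\mu_\xi(\cdot|I))-b(R)\big|\Big]\le\ve.
\]
\end{proposition}

\begin{proof}
Let $\ve'>0$, and let $M$ and $c$ be given by Proposition~\ref{prop:pattern} for $p=p_0/2$ and $\ve'$. Take integers $\ell\ge1$ and $k\ge\ell\log M+\log s_0$, and set $r=R/2^k$. Fix a choice of $\xi(\cdot)$. For a subinterval $J$ with $|J|\ge r$ and $\mu(J)>0$, let $\varphi(J)\in[0,1]$ be the entropy of $\mu(\cdot|J)$ on $\D_r(J)$, divided by $k$.

For $0\le j\le\ell$, let $I_j$ be the subinterval of length $R/M^j$ containing $x$. Set $\varphi_j=\varphi(I_j)$ and $\F_j=\sigma(\omega,I_j)$. Then $\varphi_0=e_k(\mu(\cdot|I))$. By the chain rule for entropy,
\begin{equation}\label{eq:mart}
\Q[\varphi_{j+1}|\F_j]=\varphi_j-\theta_j,\qquad\text{with }0\le\theta_j\le k^{-1}\log M.
\end{equation}
Hence $\Q[(\varphi_{j+1}-\varphi_j)^2]=\Q[\varphi_{j+1}^2]-\Q[\varphi_j^2]+2\Q[\varphi_j\theta_j]$, and
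\begin{equation}\label{eq:energy}
\sum_{j<\ell}\Q[(\varphi_{j+1}-\varphi_j)^2]\le3.
\end{equation}

Fix $j<\ell$, and consider the scale $s=R/M^{j+1}$. If $\mathcal B$ occurs at $J\in\D_s(I)$ and $\mu(J)>0$, then by (\ref{eq:local}) we have $\varphi(J)=\psi(J)$, where $\psi(J)$ is the entropy of $\nu_J$ on $\D_r(J)$ divided by $k$. The variable $\psi(J)$ is determined by $D(x_J,3s)$. Let $b_j$ be a median of $\psi$ under $\P(\cdot|\mathcal B)$. It does not depend on $\xi(\cdot)$. The events
\[
\mathcal P^-=\mathcal B\cap\{\psi\le b_j\}\qquad\text{and}\qquad\mathcal P^+=\mathcal B\cap\{\psi\ge b_j\}
\]
are patterns of probability at least $p_0/2$. By (\ref{eq:dom}), outside an event of $\Q$-measure at most $2C_0\ve'$, the interval $I_j$ satisfies (\ref{eq:pattern}) for both of them. In that case,
\[
\Q[(\varphi_{j+1}-\varphi_j)^2|\F_j]\ge c\,(\varphi_j-b_j)^2.
\]
Indeed, if $\varphi_j\ge b_j$, then with conditional probability at least $c$ the pattern $\mathcal P^-$ occurs at $I_{j+1}$, so that $\varphi_{j+1}\le b_j$. If $\varphi_j<b_j$, we use $\mathcal P^+$ instead. Therefore
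\[
\Q[(\varphi_j-b_j)^2]\le c^{-1}\Q[(\varphi_{j+1}-\varphi_j)^2]+2C_0\ve'.
\]

By (\ref{eq:mart}), $|\varphi_0-\Q[\varphi_j|\F_0]|\le k^{-1}\ell\log M$. Let $b(R)$ be the average of $b_0,\dots,b_{\ell-1}$. From (\ref{eq:energy}) and the Cauchy--Schwarz inequality,
\[
\Q\big[|\varphi_0-b(R)|\big]\le\frac{\ell\log M}k+\frac1\ell\sum_{j<\ell}\Q\big[|\varphi_j-b_j|\big]\le\frac{\ell\log M}k+\Big(\frac3{c\ell}+2C_0\ve'\Big)^{1/2}.
\]
It remains to choose $\ve'$ small, then $\ell$ large, and finally $k$ large.
\end{proof}

\subsection{Existence of the exponent}

We first observe that there is $c_*>0$ such that, for all intervals of length $R\ge64$,
\begin{equation}\label{eq:mass}
\E\Big[\sup_\xi\mu_\xi(I)\Big]\ge c_*.
\end{equation}
Indeed, for small $c$, with probability bounded below, the rectangle $[x_I-R/16,x_I+R/16]\times[0,2R]$ has an open top--bottom crossing and $T(D_I,R/32,c)$ holds. The walk started from the top of this crossing then stops in $I$ with probability at least $c$.

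\begin{proposition}\label{prop:lln}
There is $\beta\in[0,1]$ such that, for $|I|=R$ and uniformly in $r\ge1$ as $R/r\to\infty$,
\begin{equation}\label{eq:lln}
\E\Big[\sup_\xi\sum_{J\in\D_r(I)}\mu_\xi(J)\,\big|\log\mu_\xi(J)+\beta\log(R/r)\big|\Big]=o\big(\log(R/r)\big).
\end{equation}
\end{proposition}

\begin{proof}
\textsc{First step: $b(R)$ hardly depends on $R$.} Take $m=1$. The gasket has positive diameter, and $Y_0\in(0,1)^2$ almost surely by a first moment bound. So there are a box $\Lambda$ as in Lemma~\ref{lem:exit} and $\eta>0$ such that
\[
G_\eta=G\cap\{\|Y_0-u\|<(1-\eta)a\}
\]
has positive probability. The measure $\E[\1_{G_\eta}\mu_\Lambda]$ has no atom, since by RSW a macroscopic cluster is unlikely to come close to a given point. By repeatedly halving a side of $\Lambda$, we can thus find a segment $I_\infty$ with $w:=\E[\1_{G_\eta}\mu_\Lambda(I_\infty)]>0$, whose length is less than a tenth of $\eta a$ and less than a tenth of its distance to the corners.

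For $n$ a power of two, let $I^{(n)}$ be the corresponding interval of $\lfloor Nu\rfloor+\partial\Lambda_n$. Its length runs through all large powers of two. The lattice symmetries $(x_1,x_2)\mapsto\pm(x_2,x_1)$ act transitively on the four sides, so we may view $I^{(n)}$ as an interval of $L$. On $G_\eta$, for large $n$, the restriction of $\tilde\mu_n$ to $I^{(n)}$ coincides with that of some $\mu_\xi$, either for the percolation configuration or for the one with colours exchanged.

Let $\ve>0$, and let $k$ and $b(\cdot)$ be given by Proposition~\ref{prop:conc}. By the last remark,
\[
\limsup_{n\to\infty}\E\Big[\1_{G_\eta}\,\tilde\mu_n(I^{(n)})\,\big|e_k(\tilde\mu_n(\cdot|I^{(n)}))-b(|I^{(n)}|)\big|\Big]\le2\ve.
\]
By Lemma~\ref{lem:exit} and the absence of atoms, the masses of the $2^k$ subintervals of $I^{(n)}$ converge almost surely on $G_\eta$. Hence $\E[\1_{G_\eta}\tilde\mu_n(I^{(n)})]\to w$, and
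\[
\E\big[\1_{G_\eta}\,\tilde\mu_n(I^{(n)})\,e_k(\tilde\mu_n(\cdot|I^{(n)}))\big]\longrightarrow w\beta_\ve
\]
for some $\beta_\ve\in[0,1]$. It follows that $\limsup_R|b(R)-\beta_\ve|\le2\ve/w$. So there is $R_*\ge2^k$ such that, for $|I|\ge R_*$,
\begin{equation}\label{eq:block}
\E\Big[\sup_\xi\mu_\xi(I)\,\big|e_k(\mu_\xi(\cdot|I))-\beta_\ve\big|\Big]\le C_1\ve,
\end{equation}
where $C_1=1+3/w$ does not depend on $\ve$.

\smallskip
\textsc{Second step: summing over blocks of scales.} Fix a choice of $\xi(\cdot)$. Let $q$ be the largest integer with $R2^{-qk}\ge\max(r,R_*)$, so that $qk=\log(R/r)+O(1)$. Here and below, $O(\cdot)$ may depend on $\ve$. For $j\le q$, now let $I_j$ be the subinterval of length $R2^{-jk}$ containing $x$, and $\F_j=\sigma(\omega,I_j)$. Let $J(x)\in\D_r(I)$ contain $x$, and set $X_j=-\log\mu(I_{j+1}|I_j)$. Then
\[
-\log\mu(J(x))=-\log\mu(I)+\sum_{j<q}X_j-\log\mu(J(x)|I_q).
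\]
The first and last terms on the right are nonnegative and have $\Q$-integral $O(1)$. We have $\Q[X_j|\F_j]=k\,e_k(\mu(\cdot|I_j))$ and $\Q[X_j^2]=O(1)$. The variables $X_j-\Q[X_j|\F_j]$ are orthogonal, so their sum is $O(\sqrt q)$ in $L^1(\Q)$. Finally, (\ref{eq:dom}) and (\ref{eq:block}) give $\Q[|e_k(\mu(\cdot|I_j))-\beta_\ve|]\le C_0C_1\ve$.

Thus the left-hand side of (\ref{eq:lln}), with $\beta_\ve$ in place of $\beta$, is at most $(C_0C_1\ve+o(1))\log(R/r)$. Comparing two values of $\ve$ and using (\ref{eq:mass}), we get $c_*|\beta_\ve-\beta_{\ve'}|\le C_0C_1(\ve+\ve')$. Hence $\beta=\lim_{\ve\to0}\beta_\ve$ exists and satisfies (\ref{eq:lln}).
\end{proof}

\subsection{The dimension drop}

We now build a pattern in which one branch of the cluster has very many contacts with $L$, while another branch still takes a fixed share of the harmonic measure. For $|J|=s$, write $J^-=[x_J-s/8,x_J+s/8)$.

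\begin{lemma}\label{lem:unbalanced}
There exist $c_1,p_1,s_1>0$ and, for every $s\ge s_1$, a pattern $\mathcal U$ at scale $s$ with $\P(\mathcal U)\ge p_1$, such that the following holds. Suppose that $\mathcal U$ occurs at $J\in\D_s(I)$, that $|I|\ge8s$ and that $\mu_\xi(J)>0$. Then the support $V$ of $\mu_\xi$ satisfies $\#(V\cap J)\ge s\,\pi(1,s)$ and
\[
\frac{\#(V\cap J^-)}{\#(V\cap J)}+c_1\le\mu_\xi(J^-|J)\le1-c_1.
\]
\end{lemma}

\begin{proof}
Take $x_J=0$. We define three events.

Let $\mathcal L$ be the event that there are an open left--right crossing of $[-s/2,s/2]\times[s/4,s/2]$, called the bridge, and an open top--bottom crossing of $[5s/16,7s/16]\times[0,s/2]$, called the leg. By RSW, $\P(\mathcal L)\ge p_2>0$.

Let $\mathcal T$ be the event that $T([-s/16,s/16]\times[0,2s],s/32,c_2)$ holds, and that at most $C_2s\,\pi(1,s)$ sites of $J^-$ have an open path in $\HH$ to distance $s/16$. By Lemma~\ref{lem:tube}, (A1) and Markov's inequality, we can fix $c_2\le1\le C_2$ so that $\P(\mathcal T^c)\le p_0p_2/2$.

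Set $C_3=2C_2/c_2$. Let $\mathcal I$ be the event that an open left--right crossing of $[s/4,s/2)\times[s/8,s/4]$ is joined to at least $C_3s\,\pi(1,s)$ sites of $L$, by open paths in $[s/4,s/2)\times[0,s/4]$ which meet $L$ only at their endpoint. We claim that $\P(\mathcal I)$ is bounded below for large $s$. Cut $[s/4,s/2)$ into $t$ intervals $[y,y+4r)$, where $t$ is a power of two and $r=s/(16t)$. For $x\in[y+r,y+2r)$, consider the event that $x$ is joined to an open left--right crossing of $[y,y+4r)\times[r,2r]$, by an open path in $[y,y+4r)\times[0,2r]$ meeting $L$ only at $x$. It has probability at least $c\,\pi(1,r)$. By Lemma~\ref{lem:second}, with probability at least $c$, it occurs for at least $cr\,\pi(1,r)$ values of $x$. Require this for each $y$. Require also an open top--bottom crossing of each $[y,y+4r)\times[r,s/4]$, and an open left--right crossing of $[s/4,s/2)\times[s/8,s/4]$. By FKG, all of this has probability at least $c(t)>0$, and it produces at least $cs\,\pi(1,r)$ suitable sites. By (A1), this exceeds $C_3s\,\pi(1,s)$ if $t$ is a large enough constant, which proves the claim.

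The events $\mathcal L$ and $\mathcal I$ are increasing and determined by $D(0,s/2)$, and $\mathcal B$ is increasing in the sites of $D(0,s/2)$. Moreover $\mathcal T$ and $\mathcal I$ are independent. By FKG, applied conditionally on the sites outside $D(0,s/2)$,
\[
\P(\mathcal B\cap\mathcal L\cap\mathcal I\cap\mathcal T)\ge\big(p_0p_2-\P(\mathcal T^c)\big)\P(\mathcal I)\ge\tfrac12\,p_0p_2\,\P(\mathcal I).
\]
Let $\mathcal U$ be the intersection of this event with $T(D(0,2s),s/32,c_3)$, where $c_3$ is small enough for $\P(\mathcal U)$ to remain bounded below.

Suppose that $\mathcal U$ occurs, and let $v$ be the open site of the bottleneck. It has height at least $s$, and the walk visits it with probability at least $\mu_\xi(J)$. The part of a stem between $v$ and $L$ lies in $D(0,2s)$. Applying $\mathcal T$ to it gives $\mu_\xi(J^-)\ge c_2\mu_\xi(J)$. Next let $\Gamma$ be the union of the bridge, the leg, and the part of the stem obtained by going from $v$ towards $L$ until height $s/4$ is first reached. This set is connected, and all its sites of height less than $s/4$ belong to the leg. Hence $\mu_\xi(J\setminus J^-)\ge c_3\mu_\xi(J)$.

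Finally, the leg meets the crossing in $\mathcal I$. So each site counted in $\mathcal I$ can be reached from $v$ without hitting $L$ earlier, and belongs to $V$. Thus $\#(V\cap J)\ge C_3s\,\pi(1,s)$, while $\#(V\cap J^-)\le C_2s\,\pi(1,s)$. The lemma follows with $c_1=\min(c_2/2,c_3)$.
\end{proof}

\begin{proposition}\label{prop:drop}
We have $0<\beta<\frac23$.
\end{proposition}

\begin{proof}
Let $|I|=R$ be large. By (\ref{eq:mass}), choose $\xi(\cdot)$ with $\E[\mu(I)]\ge c_*/2$. Let $V$ be the support of $\mu(\cdot|I)$, let $\lambda$ be the uniform measure on $V$, and let $\mathsf H$ be the entropy of $\mu(\cdot|I)$. The relative entropy of $\mu(\cdot|I)$ with respect to $\lambda$ is $\log\#V-\mathsf H$. By Proposition~\ref{prop:lln} with $r=1$,
\begin{equation}\label{eq:H}
\E[\mu(I)\,\mathsf H]=\beta\,\E[\mu(I)]\log R+o(\log R).
\end{equation}
Each site of $V$ has an open path in $\HH$ to distance $R$, so $\E[\#V]\le R\,\pi(1,R)$. Applying $\log y\le2y$ to $y=\#V/(R\,\pi(1,R))$ and using (A1), we get
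\begin{equation}\label{eq:V}
\E[\mu(I)\log\#V]\le\tfrac23\,\E[\mu(I)]\log R+o(\log R).
\end{equation}

Let $M$ and $c$ be given by Proposition~\ref{prop:pattern} for $p=p_1$ and $\ve=c_*/(4C_0)$. For $s_1\le s\le R/M$, let $m_s$ be the total $\mu$-mass of the intervals of $\D_s(I)$ at which $\mathcal U$ occurs. By (\ref{eq:dom}), the intervals of $\D_{Ms}(I)$ for which (\ref{eq:pattern}) fails have expected total mass at most $c_*/4$. Hence $\E[m_s]\ge cc_*/4$.

Suppose that $\mathcal U$ occurs at $J\in\D_s(I)$, and consider $\mu(\cdot|J)$ and $\lambda(\cdot|J)$ on the partition $\D_{s/8}(J)$. The set $J^-$ is a union of elements of this partition. By Lemma~\ref{lem:unbalanced} and Pinsker's inequality, the entropy of the first measure, and its relative entropy with respect to the second, are both at least a constant $c_4>0$. Now apply the chain rules for entropy and relative entropy along the partitions $\D_s(I)$, where $s$ runs through the powers of $8$. All terms are nonnegative. Summing over the powers of $8$ in $[s_1,R/M]$, we obtain
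\[
\mu(I)\,\mathsf H\ge c_4\sum_sm_s\qquad\text{and}\qquad\mu(I)\,(\log\#V-\mathsf H)\ge c_4\sum_sm_s.
\]
The right-hand sides have expectation at least $c_5\log R$ for large $R$, with $c_5>0$. Since $\E[\mu(I)]\le1$, (\ref{eq:H}) and (\ref{eq:V}) give $\beta\ge c_5$ and $\frac23-\beta\ge c_5$.
\end{proof}

\subsection{Polynomial error bounds}

\begin{proposition}\label{prop:poly}
For every $\delta>0$ there are $c,C>0$ such that, for $|I|=R$ and $r\le R$,
\[
\E\Big[\sup_\xi\sum_{J\in\D_r(I)}\mu_\xi(J)\,\1_{\{\mu_\xi(J)\notin[(r/R)^{\beta+\delta},(r/R)^{\beta-\delta}]\}}\Big]\le C(r/R)^c.
\]
\end{proposition}

\begin{proof}
Set $\ve=\delta/3$. We transfer Proposition~\ref{prop:lln} to the quantities $h_I(J)$, and then use their submultiplicativity.

\smallskip
\textsc{First step.} We claim that, for $R=2^kr$ and uniformly in $r$,
\begin{equation}\label{eq:hconc}
\sum_{J\in\D_r(I)}\E\big[h_I(J)\,\1_{\{|\log h_I(J)+\beta k|>\ve k\}}\big]\xrightarrow[k\to\infty]{}0.
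\end{equation}
Let $\ve_1>0$, and apply Lemma~\ref{lem:compare} with $\ve_1$. We discard three contributions. The intervals $J$ for which $\G_J$ fails contribute at most $C_0\ve_1$, by the independence used in the proof of Proposition~\ref{prop:dom}. The other intervals contribute at most $\ve_1$ on the event $\{\kappa_I>\kappa_0\}$ if $\kappa_0$ is large, by (\ref{eq:compare2}) and (A3). The $O(K)$ intervals within distance $Kr$ of an end of $I$ contribute $o(1)$, since $\E[h_I(J)]\le\pi(2r,R)$.

For each remaining $J$, the set $L\cap D(x_J,Kr/2)$ is covered by two intervals of $\D_{Kr}(I)$. By (\ref{eq:compare}), one of them, say $J'$, satisfies
\[
h_I(J)\le(2\kappa_0/c)\,\mu_{\xi_i}(J')\qquad\text{for some }i\le\kappa_I\le\kappa_0.
\]
Each pair $(i,J')$ is associated in this way with at most $3K$ intervals $J$. Call the pair typical if $|\log\mu_{\xi_i}(J')+\beta k|\le\ve k/2$. By Proposition~\ref{prop:lln} and Markov's inequality, the intervals associated with atypical pairs contribute $o(1)$. Those associated with typical pairs satisfy $h_I(J)\le2^{-(\beta-\ve)k}$ when $k$ is large, and there are at most $3K\kappa_02^{(\beta+\ve/2)k}$ of them. So the ones with $h_I(J)<2^{-(\beta+\ve)k}$ also contribute $o(1)$. As $\ve_1$ is arbitrary, (\ref{eq:hconc}) follows.

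\smallskip
\textsc{Second step.} For $\theta>-1$, set $a_\theta(R,r)=\sum_{J\in\D_r(I)}\E[h_I(J)^{1+\theta}]$. By (\ref{eq:submult}),
\[
a_\theta(R,r)\le a_\theta(R,r')\,a_\theta(r',r),\qquad r\le r'\le R.
\]
Fix $t>0$ with $2^{t\ve}\ge2C_0$, and take $\theta=\pm t/k$. In $a_\theta(2^kr,r)$, the terms with $|\log h_I(J)+\beta k|\le\ve k$ contribute at most $C_02^{-\theta\beta k+t\ve}$, by Proposition~\ref{prop:dom}. Those with $h_I(J)<2^{-2k}$ contribute at most $2^{-k+2t}$. For the others, $h_I(J)^\theta\le2^{2t}$, so they contribute $o(1)$ by (\ref{eq:hconc}). We can therefore fix $k>t$ such that
\[
a_\theta(2^kr,r)\le2^{-k(\theta\beta-2|\theta|\ve)}
\]
for all $r$ and both signs of $\theta$. Iterating, we get $a_\theta(R,r)\le C(r/R)^{\theta\beta-2|\theta|\ve}$ for all $r\le R$.

Finally, $\mu_\xi(J)\le h_I(J)$ for every $\xi$. By Markov's inequality, with $\theta=t/k$, the expectation in the proposition is at most
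\[
(r/R)^{-\theta(\beta-\delta)}a_\theta(R,r)+(r/R)^{\theta(\beta+\delta)}a_{-\theta}(R,r)\le2C(r/R)^{\theta\ve}.\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The discrete setting}

Let $R$ be a power of two with $R\le\eta n/10$. We can choose a family $\mathcal J_R$ of at most $8n/R$ disjoint intervals of length $R$ on the sides of $\Lambda_n$, which are at distance at least $2R$ from the corners and cover all sites of $\partial\Lambda_n$ at distance more than $4R$ from the corners. Let $I\in\mathcal J_R$ and $\|z\|\le(1-\eta)n$. After a lattice symmetry, $\mu_n^z$ coincides on $I$ with $\mu_\xi$, for an exterior $\xi$ in which the three other sides are absorbing.

Let $\mathcal C_R$ be the event that, for some corner, an open path in $\Lambda_n$ goes from distance $4R$ to distance $\eta n/2$ from it. By RSW, $\P(\mathcal C_R)\le C(R/n)^c$. Outside $\mathcal C_R$, the measure $\mu_n^z$ is carried by the intervals of $\mathcal J_R$.

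\begin{proof}[Proof of Proposition~\ref{prop:global}]
We may assume that $\delta<\beta$ and that $t=r/n$ is small. Let $\alpha\in(0,\delta/4]$, and let $r'$ and $R$ be the powers of two with $r'\le r<2r'$ and $R\le nt^\alpha<2R$. Then $t/2\le r'/R\le2t^{1-\alpha}$. For $I\in\mathcal J_R$, let $Z_I$ be the supremum appearing in Proposition~\ref{prop:poly}, with $r'$ and $\delta/2$ in place of $r$ and $\delta$. Set
\[
Z_{n,r}=\1_{\mathcal C_R}+\sum_{I\in\mathcal J_R}Z_I+5t^{\delta/8}.
\]
This variable depends only on the required sites. Its mean is at most $Ct^{c\alpha}+Ct^{-\alpha}t^{c(1-\alpha)}+5t^{\delta/8}$, which is polynomially small in $t$ if $\alpha$ is small.

For $J\in\D_{r'}(I)$, let $J^+$ be obtained by adding $2r'$ sites at each end of $J$. If $x\in J$, then $J\subset B(x,r)\cap\partial\Lambda_n\subset J^+$. The sum of $\mu_n^z(J^+)$ over all $I$ and $J$ is at most $5$. So the intervals with $\mu_n^z(J^+)>t^{-\delta/8}\mu_n^z(J)$ have total mass at most $5t^{\delta/8}$. Hence, for $x$ outside a set of $\mu_n^z$-measure at most $Z_{n,r}$,
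\[
(t/2)^{\beta+\delta/2}\le\mu_n^z(B(x,r))\le t^{-\delta/8}(2t^{1-\alpha})^{\beta-\delta/2}\le2t^{\beta-7\delta/8}.
\]
For small $t$, these bounds lie in $[t^{\beta+\delta},t^{\beta-\delta}]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Let $Z\ge0$ be determined by $\Lambda_n\setminus\Lambda_{n/2}$. By independence and RSW,
\begin{equation}\label{eq:cond}
\E_n[Z]\le\frac{\P(0\leftrightarrow\partial\Lambda_{n/2})}{\P(0\leftrightarrow\partial\Lambda_n)}\,\E[Z]\le C\,\E[Z].
\end{equation}
By quasi-multiplicativity of the one-arm probability, the bound $C\,\E[Z]$ also holds under $\P_N$ for all $N\ge2n$. It therefore holds for the incipient infinite cluster, whose law is the limit of $\P_N$~\cite{KesIIC}. Since $B(x,1)$ contains no site other than $x$, (\ref{eq:main}) follows from Proposition~\ref{prop:global} with $\eta=1/2$ and $r=1$. The bounds on $\beta$ are given by Proposition~\ref{prop:drop}.

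It remains to estimate $\#V_n$. By (\ref{eq:cond}), $\E_n[\#V_n]\le Cn\,\pi(1,n/4)=n^{2/3+o(1)}$. For the lower bound, let $\ve>0$. Take $R$ comparable to $n$, with $R/n$ so small that $\P(\mathcal C_R)\le\ve$. The family $\mathcal J_R$ has bounded size. By Proposition~\ref{prop:pattern}, there is $M$ such that, with probability at least $1-\ve$, all its intervals satisfy (\ref{eq:pattern}) for the pattern $\mathcal U$ at scale $s=R/M$. By (\ref{eq:cond}), with $\P_n$-probability at least $1-2C\ve$, the pattern $\mathcal U$ thus occurs at an interval of positive harmonic measure. Lemma~\ref{lem:unbalanced} then gives $\#V_n\ge s\,\pi(1,s)=n^{2/3+o(1)}$. The same argument applies to the incipient infinite cluster.
\end{proof}

\subsection{The continuous setting}

\begin{proof}[Proof of Theorem~\ref{thm:continuous}]
Let $a$ be as in Lemma~\ref{lem:exit}. It suffices to work on the event $G_\eta=G\cap\{\|Y_0-u\|<(1-\eta)a\}$, for a fixed $\eta>0$. For $\delta>0$ and $t\in(0,1)$, let $F_t$ be the set of points $x$ such that
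\[
\mu_\Lambda(B(x,ta/2))>t^{\beta-\delta}\qquad\text{or}\qquad\mu_\Lambda(B(x,2ta))<t^{\beta+\delta}.
\]
By Lemma~\ref{lem:exit}, we can couple points $x_n$ with law $\tilde\mu_n$ and a point $x$ with law $\mu_\Lambda$ so that $x_n/N\to x$. By the portmanteau theorem, all limit points of $\tilde\mu_n(B(x_n,tn))$ lie between $\mu_\Lambda(B(x,ta/2))$ and $\mu_\Lambda(B(x,2ta))$. Consequently,
\[
\mu_\Lambda(F_t)\le\liminf_{n\to\infty}\mathrm{err}_\delta(\tilde\mu_n;tn,n).
\]
Proposition~\ref{prop:global}, applied to both colours, and Fatou's lemma give $\E[\1_{G_\eta}\mu_\Lambda(F_t)]\le Ct^c$. By the Borel--Cantelli lemma, almost surely on $G_\eta$, $\mu_\Lambda$-almost every $x$ belongs to only finitely many of the sets $F_{2^{-j}}$. The limit in the theorem follows by monotonicity in $r$, since $\delta$ is arbitrary. The value of the Hausdorff dimension is a standard consequence of this limit.
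\end{proof}

\section{Comments and questions}\label{sec:comments}

Sections~\ref{sec:half} and~\ref{sec:beta} only concern a straight piece of boundary in a lattice direction. The proof of Theorem~\ref{thm:discrete} therefore applies, with the same $\beta$, to the hexagons which are the balls for the graph distance of the full lattice.

Theorem~\ref{thm:discrete} also shows that a typical accessible site receives much less than the average mass. Take $\delta<\frac23-\beta$. With high probability, the sites outside a set of size $n^{\beta+\delta}$ have total mass at most $n^{-c/2}$. So all but a vanishing fraction of the sites of $V_n$ have mass at most $n^{-2/3-c/4}$.

On critical trees, the exponent is an explicit functional of the law of a conductance~\cite{CLG,Lin}. Our construction gives no such formula.

\smallskip
\noindent{\bf Question 1.} \textit{Can $\beta$ be expressed in terms of the $\mathrm{CLE}_6$ resistance form?}

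\smallskip
\noindent{\bf Question 2.} \textit{Is there an analogue of Theorem~\ref{thm:discrete} for balls in the chemical distance of the cluster?}

\section{Appendix: proofs postponed from Section~\ref{sec:half}}\label{sec:appendix}

\subsection{Proof of Lemma~\ref{lem:second}}

Put $d=s\max(1,|i-j|)$. On $E_i\cap E_j$, there are arms around $x_i$ and around $x_j$ from scale $s$ to scale $d$, and an arm around both from scale $d$ to scale $r$, in three disjoint half-annuli. By (A1),
\[
\P(E_i\cap E_j)\le C\pi(s,d)^2\pi(d,r)\le C\,\frac{\pi(s,r)^2}{\pi(d,r)}\le C\pi(s,r)^2(r/d)^{1/2}.
\]
The number $Z$ of events which occur thus satisfies $\E[Z^2]\le C(r/s)^2\pi(s,r)^2$ and $\E[Z]\ge p(r/s)\pi(s,r)$. We conclude by the Paley--Zygmund inequality.\qed

\subsection{Proof of Lemma~\ref{lem:tube}}

If $r$ is bounded, the walk can follow a given path step by step, so we assume that $r$ is large. Consider percolation in the box of side $N=8r$ centred at $x$. By (A3), the number of monochromatic clusters of diameter at least $\delta r$ is tight. It therefore suffices to treat the sets $\Gamma$ contained in the $m$-th largest cluster $\mathcal X_N$, for a fixed $m$.

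Write $\mathsf R=q_N^{-1}\mathsf R_N$, and let $\mathcal E$ be the correspondingly normalized energy. In Theorem~\ref{thm:input}(a), the limit space is compact and the limit map is continuous. So there are deterministic $a>0$ and integers $n_1,n_2$ such that, for large $N$ and with probability as close to $1$ as we wish:
\begin{enumerate}
\item[(i)] $\mathsf R(y,y')\le a$ implies $\|y-y'\|\le\delta r$;
\item[(ii)] $\mathcal X_N$ is covered by $n_1$ balls of $\mathsf R$-radius $a/8$;
\item[(iii)] $\mathcal X_N$ has a partition into at most $n_2$ cells of $\mathsf R$-diameter at most $a/(10n_1)$.
\end{enumerate}

Fix $z\in\mathcal X_N$, and let $O=\{y:\mathsf R(z,y)>a\}$. We bound $\mathsf R(z,O)$ from below by a standard argument (compare~\cite{Kig,Cro}). The centre $w$ of a ball in (ii) which meets $O$ satisfies $\mathsf R(z,w)\ge7a/8$. Let $f_w$ be the potential equal to $1$ at $z$ and to $0$ at $w$. Then $\mathcal E(f_w)\le8/(7a)$, and $f_w(y)^2\le\mathcal E(f_w)\mathsf R(y,w)\le1/7$ on the ball. The function $\min_w(2f_w-1)^+$ equals $1$ at $z$, vanishes on $O$, and has energy at most $4\sum_w\mathcal E(f_w)\le5n_1/a$. Thus $\mathsf R(z,O)\ge a/(5n_1)$. If $z'$ is in the same cell as $z$, we deduce (see~\cite[Chapter~2]{LP}) that
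\[
P_z(\text{the walk hits }O\text{ before }z')\le\frac{\mathsf R(z,z')}{\mathsf R(z,O)}\le\frac12.
\]
By (i), the walk from $z$ thus reaches $z'$ while staying within distance $\delta r$ of $z$ with probability at least $1/2$.

Now take a self-avoiding path in $\Gamma$ from the starting point to $L$. Ask the walk to go in this way to the last site of the path lying in its current cell, then to make one step along the path, and repeat. No cell is used twice. Hence, with probability at least $12^{-n_2}$, the walk hits $L$ while staying within distance $\delta r$ of $\Gamma$.\qed

\subsection{Proof of Lemma~\ref{lem:exit}}

Let $\tau(a)=\inf\{t:\|Y_t-u\|\ge a\}$. This is a nondecreasing random function of $a$, so for all but countably many $a$ it is almost surely continuous at $a$. Fix such an $a$. A diffusion associated with a resistance form on a compact space hits every point in finite time~\cite{Kig,Cro}. Hence, on $G$, we have $\tau(a+\ve)<\infty$ for small $\ve$. Suppose that the rescaled paths converge to $Y$ locally uniformly. The rescaled boxes converge to $\Lambda$, so the hitting times of their boundaries eventually lie in $[\tau(a-\ve),\tau(a+\ve)]$, for every small $\ve>0$. Since $Y$ is continuous, the hitting points converge to $Y_{\tau(a)}$. We conclude by Theorem~\ref{thm:input}(b) and the Skorokhod representation theorem.\qed

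\subsection{Proof of Lemma~\ref{lem:bottle}}

Let $\pi_4(d,s)$ be the probability of four arms of alternating colours between scales $d$ and $s$ in the full plane. It is quasi-multiplicative, and $\pi_4(d,s)\ge c(d/s)^{2-c}$; see~\cite{KesSc,Nol,SW}.

For $v\in[-s/64,s/64]\times[11s/8,13s/8]$, let $E_v$ be the event that $v$ lies on a stem, and on an arch of $A(0;s,2s)$ whose other sites are all closed. Kesten's separation of arms~\cite{KesSc,Nol} lets us prescribe where four arms from $v$ land at distance $s/100$, and extend them by RSW along disjoint corridors, at a constant cost. This gives $\P(E_v)\ge c\,\pi_4(1,s)$. Conversely, $E_v$ implies four alternating arms from $v$ to distance $s/4$. With $d=\max(1,\|v-w\|)$, we get
\[
\P(E_v\cap E_w)\le C\pi_4(1,d)^2\pi_4(d,s)\le C\pi_4(1,s)^2(s/d)^{2-c}.
\]
The number $Z$ of sites $v$ for which $E_v$ occurs therefore satisfies $\E[Z]\ge cs^2\pi_4(1,s)$ and $\E[Z^2]\le Cs^4\pi_4(1,s)^2$. Hence $\P(\mathcal B)\ge\P(Z>0)\ge c$.\qed

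\end{document}
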